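\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[algo2e,ruled,linesnumbered,vlined]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\EE}{\mathcal{E}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\eps}{\varepsilon}

\title{Dynamic Effective Resistances and Approximate Schur Complement\\ on General Graphs in Subpolynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast $(1+\eps)$-approximate all-pairs effective resistances can be maintained under edge insertions and deletions. Goranci, Henzinger and Peng achieved $\tilde O(\sqrt n/\eps^2)$ worst-case time per operation in $\sqrt n$-separable graphs. In general graphs the best bound has been $n^{2/3+o(1)}\eps^{-O(1)}$ amortized time. We give a randomized algorithm for \emph{general} graphs with polynomially bounded weights whose \emph{worst-case} update and query time, against an oblivious adversary, is
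\[ 2^{O(\sqrt{\log n\cdot\log(\log n/\eps)})}. \]
This is $n^{o(1)}$ whenever $\eps=n^{-o(1)}$. Under the OMv conjecture, no such bound is possible when $\eps$ is polynomially small. The same data structure returns an approximate Schur complement onto any queried vertex set $K$ in $|K|\,n^{o(1)}$ time.

The main ingredient is a dynamic approximate Schur complement that shrinks a graph by an arbitrary factor while the number of its edges that change per update stays polylogarithmic.
\end{abstract}

\section{Introduction}

The effective resistance between two vertices measures how hard it is to send an electrical current from one to the other. It governs the sampling probabilities in spectral sparsification~\cite{SS11}, and it is a basic tool in algorithms for maximum flow~\cite{CKMST11} and random spanning trees~\cite{DKPRS17}. In a static $m$-edge graph, $\tilde O(m/\eps^2)$ preprocessing time suffices to approximate the effective resistance of any pair in $\tilde O(1/\eps^2)$ time~\cite{SS11}. (The notation $\tilde O$ suppresses polylogarithmic factors.)

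When the graph changes, the known bounds are far weaker. Goranci, Henzinger and Peng~\cite{GHP18}, improving on~\cite{GHP17}, obtained $\tilde O(\sqrt n/\eps^2)$ worst-case update and query time for planar graphs and other graphs with quickly computable $\sqrt n$-separators. Durfee, Gao, Goranci and Peng~\cite{DGGP19} gave the first sublinear bounds for approximation in general graphs. Chen, Goranci, Henzinger, Peng and Saranurak~\cite{CGHPS20} improved these to $n^{2/3+o(1)}\eps^{-O(1)}$ amortized time. This line of work raised the question of whether subpolynomial time is possible. To our knowledge the question was open even for planar graphs. In this paper we answer it for all graphs.

\paragraph{Effective Resistances.}
Let $G=(V,E,w)$ be an undirected graph with positive weights. The \emph{energy} of $x\in\R^V$ is the Laplacian quadratic form $\EE_G(x)=\sum_{e=uv}w_e(x_u-x_v)^2$. The \emph{effective resistance} is
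\[ R_G(s,t)=\sup\{(x_s-x_t)^2:\EE_G(x)\le 1\}. \]
It is infinite if $s$ and $t$ are disconnected, and equals $\chi_{s,t}^T\mathbf L^\dagger\chi_{s,t}$ otherwise, where $\mathbf L$ is the Laplacian and $\chi_{s,t}=\mathbf 1_s-\mathbf 1_t$.

\paragraph{Schur Complements.}
The \emph{Schur complement} of $G$ onto a set $T\subseteq V$ of \emph{terminals} is the quadratic form $\SC_{G,T}(x)=\min\{\EE_G(y):y|_T=x\}$. For quadratic forms we write $\mathcal Q\approx_\delta\mathcal Q'$ if $e^{-\delta}\mathcal Q'\le\mathcal Q\le e^{\delta}\mathcal Q'$. A graph $H$ on $T$ with $\EE_H\approx_\delta\SC_{G,T}$ is a $\delta$-\emph{approximate Schur complement} (ASC).

\medskip
In the \emph{dynamic all-pairs effective resistances problem} we must support three operations.
\begin{itemize}
\item \textsc{Insert}$(u,v,w)$ adds the edge $uv$ with weight $w$.
\item \textsc{Delete}$(u,v)$ removes the edge $uv$.
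\item \textsc{EffectiveResistance}$(s,t)$ reports a number within a factor $1\pm\eps$ of $R_G(s,t)$.
\end{itemize}

\subsection{Our Results}

Our algorithms are Monte Carlo. The updates must not depend on their random choices, and each answer is correct with probability at least $1-n^{-c}$ for any desired constant $c$. Arithmetic operations on weights and draws of uniform random numbers have unit cost.

\begin{theorem}\label{thm:main}
Let $G$ be an $n$-vertex graph that starts with $m$ edges and undergoes edge insertions and deletions, with all weights in $[1/W,W]$. Let $\eps\in(0,1/2)$ and
\[ \tau=2^{O\left(\sqrt{\log n\cdot\log(\log(nW)/\eps)}\right)}. \]
After $(m+n)\tau$ preprocessing time, one can maintain $(1+\eps)$-approximations of
\begin{itemize}
\item all effective resistances, with worst-case update time and query time $\tau$;
\item the effective resistance of a fixed pair, with worst-case update time $\tau$ and query time $O(1)$.
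\end{itemize}
\end{theorem}

For constant $\eps$ and polynomially bounded weights, $\tau=2^{O(\sqrt{\log n\log\log n})}$. We have $\tau=n^{o(1)}$ whenever $\eps=n^{-o(1)}$ and $\log W=n^{o(1)}$. This range of $\eps$ cannot be enlarged under the Online Matrix-Vector (OMv) conjecture. Indeed, the polynomial lower bounds of~\cite{GHP18} hold for inverse polynomial accuracy, and padding their instances with isolated vertices rules out $n^{o(1)}$ time for $\eps=n^{-c}$ with any constant $c>0$.

Theorem~\ref{thm:main} is the two-terminal case of the following result.

\begin{theorem}\label{thm:asc}
In the setting of Theorem~\ref{thm:main}, with the same preprocessing and update times, one can answer the following query in worst-case time $|K|\tau$: given a nonempty set $K\subseteq V$, return an $(\eps/2)$-ASC of the current graph onto $K$.
\end{theorem}

Both theorems rest on a vertex sparsifier with low \emph{recourse}, meaning that few of its edges change per update. Below, multigraphs are given by edge lists, and isolated vertices are not stored. ``With high probability'' (w.h.p.) means with probability $1-N^{-c}$ for any desired constant $c$.

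\begin{theorem}\label{thm:core}
Let $G$ be a multigraph that always has at most $N$ vertices and edges, with weights in $[1/W,W]$, and let $\Lambda=\lceil\log_2(NW)\rceil$. Let $\delta\in(0,1/2)$, and let $k\ge2$ and $\xi\ge1$ be integers, with $k,2^\xi,\Lambda,1/\delta\le N$. For some
\[ \gamma=(\Lambda/\delta)^{O(1)}\qquad\text{and}\qquad\Pi=(k2^\xi\Lambda/\delta)^{O(1)}, \]
there is a data structure that processes up to $\xi$ batches of edge insertions, edge deletions and terminal requests. It maintains a multigraph $H$ whose vertices include the set $K$ of requested vertices. For every fixed sequence of batches, the following hold w.h.p.
\begin{enumerate}
\item After every batch, $\SC_{H,K}\approx_\delta\SC_{G,K}$. The weights of $H$ always lie in $[1/W',W']$, where $W'=WN^{O(1)}$.
\item Initialization on $m$ edges takes time $(m+1)\Pi$ and gives $H$ at most $\gamma(m/k+1)$ edges.
\item A batch of size $b$ takes time $b\Pi$ and inserts or deletes at most $\gamma b$ edges of $H$.
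\end{enumerate}
\end{theorem}

The essential feature is that $\gamma$ does not depend on $k$.

\paragraph*{Comparison to~\cite{GHP18} and~\cite{CGHPS20}.}
Theorem~\ref{thm:main} removes the separator assumption of~\cite{GHP18} and replaces $\sqrt n$ by $n^{o(1)}$, while keeping worst-case guarantees. The algorithm of~\cite{CGHPS20} is, like ours, a hierarchy of random-walk sparsifiers. Its recourse per level is polynomial in the factor by which a level shrinks the graph, and this forces a polynomial running time.

Our dependence on $\eps$ is worse than in these works: for $\eps=n^{-c}$ we get $n^{O(\sqrt c)}$, so the earlier bounds can be better when $c$ is not small. We do not know how to achieve $n^{o(1)}\eps^{-O(1)}$ time, polylogarithmic time, or correctness against adaptively chosen updates.

\subsection{Our Techniques}

Following~\cite{DGGP19}, we write the Schur complement as a sum of random walks between terminals. We handle an update by making its endpoints terminals, which cuts the walks through them. When about one vertex in $k$ is a terminal, a vertex lies on $\mathrm{poly}(k)$ walks. We must arrange that only polylogarithmically many of these are used in the sparsifier.

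Sampling the walks by effective resistance does not achieve this by itself. Suppose that $v$ is the center of a star whose $k$ leaves are terminals. Making $v$ a terminal replaces a sparse expander on the leaves by a star, so about $k$ edges change. Such a vertex has to become a terminal in advance. We therefore define the \emph{load} of a vertex, which is roughly the total leverage score (weight times effective resistance) of the edges that it would have as a terminal, and we keep every load polylogarithmic. The leverage scores in a Schur complement sum to at most its number of terminals. By symmetry, it follows that adding a few \emph{random} overloaded vertices relieves most of the others. The added terminals create new load, but there are at most half as many of them as of the vertices that caused the overload, so the process converges.

This plan needs effective resistances, which are what we set out to compute. We use upper bounds instead, namely the resistances inside the pieces of an expander decomposition with conductance about $1/k$. Short random walks estimate these, and the estimates change only near a deleted edge. To handle weights, we split the Schur complement into scales by killing the walks at different rates. Each scale has its own decomposition, with capped weights. A loop-erasure argument shows that capping loses only a constant factor.

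Several ingredients come from earlier work. Random terminals and walks rooted at edges are from~\cite{DGGP19}. The hierarchy and the promotion of congested vertices to terminals follow~\cite{CGHPS20}. Pruning an expander and decomposing the pruned part again is as in~\cite{SW19,GRST21}. The resistance estimator for expanders follows~\cite{LS23} and its dynamic version~\cite{PSYZ26}. The symmetry argument is in the style of~\cite{Cla95,CLMMPS15}, and the passage from few batches to worst-case time is due to~\cite{NSW17,JS21}.

\paragraph*{Other Related Work.}
Polylogarithmic time per operation was known in the offline setting~\cite{LPYZ20} and for unweighted graphs that remain good expanders~\cite{PSYZ26}. For graphs with only insertions or only deletions, $\tilde O(n^2/\eps^7)$ total update time is possible even against an adaptive adversary~\cite{GKPZZ26}. Hierarchies with low recourse have been used for cuts~\cite{GRST21}, for minimum-cost flow~\cite{CKLPPS22}, and for approximate distances in planar graphs~\cite{FGPP24}.

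\section{Preliminaries}

We use the parameters of Theorem~\ref{thm:core}. The symbol $\Pi$ denotes a quantity of the form $(k2^\xi\Lambda/\delta)^{O(1)}$ that may grow from line to line, and $C$ denotes a sufficiently large constant. All union bounds are over $N^{O(1)}$ events.

\subsection{Schur Complement and Approximate Schur Complement}

The following properties are standard.

\begin{fact}\label{fact}
Let $K\subseteq T\subseteq V$ and $a,b\in T$.
\begin{enumerate}
\item $\SC_{G,K}(x)=\min\{\SC_{G,T}(y):y|_K=x\}$, and $R_G(a,b)=\sup\{(y_a-y_b)^2:\SC_{G,T}(y)\le1\}$.
\item Inserting an edge $ab$ of weight $w$ adds $w(x_a-x_b)^2$ to $\SC_{G,T}(x)$.
\item $R_G$ obeys the triangle inequality and does not decrease when edges are deleted or weights are lowered. Every edge $e=uv$ satisfies $R_G(u,v)\le1/w_e$.
\end{enumerate}
\end{fact}

Let $d(v)$ be the weighted degree of $v$. An \emph{excursion} is a directed walk $\omega=(v_0,\dots,v_l)$, $l\ge1$, whose two ends lie in $T$ and whose other vertices do not. If its edges are $e_1,\dots,e_l$, its weight is
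\[ \pi(\omega)=\prod_{i=1}^{l}w_{e_i}\Big/\prod_{i=1}^{l-1}d(v_i). \]

\begin{lemma}[\cite{DPPR17}]\label{lem:exc}
$\SC_{G,T}(x)=\frac12\sum_\omega\pi(\omega)(x_{v_0}-x_{v_l})^2$, where the sum is over all excursions.
\end{lemma}

\begin{lemma}[\cite{DKPRS17}]\label{lem:static}
A $\delta$-ASC of an $m$-edge graph onto a set $K$ can be computed w.h.p.\ in time $(m+|K|)\delta^{-2}\Lambda^{O(1)}$.
\end{lemma}

The next lemma is the usual consequence of the matrix Bernstein inequality.

\begin{lemma}[\cite{SS11,Tro12}]\label{lem:bern}
Let $\Gamma=\lceil C\delta^{-2}\log N\rceil$. Let $H$ consist of independent random edges on $T$, each possibly absent. Suppose that $\Ex\,\EE_H\le\SC_{G,T}$ and that every possible edge $ab$ has weight at most $4/(\Gamma R_G(a,b))$. Then w.h.p.\ $|\EE_H(x)-\Ex\,\EE_H(x)|\le\frac\delta4\SC_{G,T}(x)$ for all $x$.
\end{lemma}

\subsection{Expander Decomposition and Pruning}

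The \emph{volume} of a vertex set in an unweighted graph is the sum of its degrees. The graph is a \emph{$\phi$-expander} if it is a single vertex, or if it is connected and every cut has at least $\phi$ times as many edges as the smaller of the volumes of its two sides.

\begin{theorem}[\cite{SW19}, Theorems 1.2 and 1.3]\label{thm:sw}
Consider an unweighted graph with $m\le N$ edges.
\begin{enumerate}
\item In time $(m/\phi)\log^{O(1)}N$ one can find, w.h.p., a set of $\phi m\log^{O(1)}N$ edges whose removal leaves components that are $\phi$-expanders.
\item Suppose that the graph is a $\phi$-expander and that $b\le\phi m/10$ edges are deleted. Given access to adjacency lists, one can find in time $O(b\phi^{-2}\log N)$ a set $P$ of volume at most $8b/\phi$, with at most $4b$ edges leaving it, such that the remaining vertices induce a $(\phi/6)$-expander.
\end{enumerate}
\end{theorem}

In part 1 we use the standard amplification: the cut-matching game is run for $\log^{O(1)}N$ rounds, so that the failure probability is $N^{-c}$ even when $m$ is small.

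\section{Useful Properties of Random Walks}\label{sec:walks}

In this section $G$ is a fixed simple graph with $m$ edges, maximum degree three and no isolated vertices. We first express its Schur complement as an expectation over short walks. We then bound the total resistance of these walks, and finally introduce the load.

\subsection{ASC as an Expectation over Killed Walks}

Let $J$ be the set of powers of two in the interval $(\delta/(16N^2W),\,W]$. We call them \emph{scales}, and note that $|J|=O(\Lambda)$. For $\mu\ge0$ put
\[ w_e^\mu=\max\{w_e-\mu,0\},\qquad c_\mu(v)=\sum_{e\ni v}\min\{w_e,\mu\}. \]
A \emph{$\mu$-walk} at $v$ crosses each incident edge $e$ with probability $w^\mu_e/d(v)$, and dies with the remaining probability $c_\mu(v)/d(v)$.

A \emph{root} is a triple $r=(u,v,\mu)$, where $e=uv$ is an edge and $\mu\in J$ satisfies $\mu<w_e$. Its \emph{mass} is $\alpha_r=(w_e^\mu-w_e^{2\mu})/2\le\mu/2$. A \emph{probe} with root $r$ has two independent \emph{sides}: a $\mu$-walk from $u$ and a $2\mu$-walk from $v$. A side is cut off once it has visited $\ell=Ck\Lambda$ distinct vertices. Let $\nu$ be the measure on probes obtained by multiplying the law of the probe with root $r$ by $\alpha_r$ and summing over $r$.

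The \emph{record} of a side lists its distinct vertices in order of first visit. Algorithms store only records. A record can be sampled exactly in time $O(\ell^4)$, because the distribution of the next new vertex, or of death, is given by an absorbing Markov chain on the vertices visited so far.

Given a terminal set $T$, a side \emph{sees} its record up to and including the first terminal, or its whole record if there is none. Let $z[T]$ be the set of vertices seen by the two sides of the probe $z$. It contains at most two terminals, and it can only shrink when $T$ grows. If both sides see a terminal, these terminals are the \emph{ends} of $z$. In that case the two sides and the root edge trace an excursion from the first end to the second.

The following lemma is proved in Appendix~\ref{app:3}. From now on we fix the set $T_0$ that it provides.

\begin{lemma}\label{lem:T0}
In time $m\Pi$ one can compute a set $T_0$ such that w.h.p.\ $|T_0|=O(m/k+\Lambda)$ and the following hold.
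\begin{enumerate}
\item The probes having a side that records $\ell$ vertices, none of them in $T_0$, have mass at most $\delta/(8NW)$.
\item Every vertex $v$ satisfies $\sum_r\Pr[v\in z_r[T_0]]\le\sigma:=30\ell k|J|$, where $z_r$ is a random probe with root $r$.
\end{enumerate}
\end{lemma}

\begin{definition}[State]\label{def:state}
Let $\kappa=\ell\sigma$. A \emph{state} consists of a terminal set $T\supseteq T_0$, edge sets $D\subseteq F$ with all endpoints in $T$, and a \emph{certificate} $X_\mu$ for each $\mu\in J$. The certificate is a spanning subgraph of $G-D$. It contains only edges with $w_e>\mu$, it contains all such edges outside $F$, and it gives $e$ the weight $\min\{w_e,\kappa\mu\}$.
\end{definition}

Later, $D$ will be the set of deleted edges, and the edges of $F\setminus D$ will be copied into the sparsifier. A probe is \emph{live} if its root edge is not in $F$. It is \emph{active} if it is live and has two distinct ends. For a probe $z$ of scale $\mu$ we write $\rho_z=R_{X_\mu}$.

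Every step of a side has $w_e>\mu$, and a step that starts at a non-terminal is not in $F$. Hence $z[T]$ is connected in $X_\mu$ when $z$ is live. For distinct $a,b\in z[T]$ this gives
\begin{equation}\label{eq:range}
R_{G-D}(a,b)\le\rho_z(a,b)\qquad\text{and}\qquad\frac1{3\kappa\mu}\le\rho_z(a,b)\le\frac{2\ell}\mu .
\end{equation}

\begin{lemma}\label{lem:mean}
In every state and for all $x\in\R^T$, with $a,b$ denoting the ends of a probe,
\[ (1-\delta/4)\,\SC_{G-D,T}(x)\ \le\ \EE_{F\setminus D}(x)+\int_{\mathrm{active}}(x_a-x_b)^2\,d\nu\ \le\ \SC_{G-D,T}(x). \]
\end{lemma}
\begin{proof}
By Fact~\ref{fact}, $\SC_{G-D,T}=\EE_{F\setminus D}+\SC_{G-F,T}$. An excursion of $G$ that uses an edge of $F$ consists of that edge alone. Thus $\SC_{G-F,T}$ is the sum in Lemma~\ref{lem:exc} over the other excursions of $G$.

Define $\pi_\mu(\omega)$ like $\pi(\omega)$, but with $w^\mu$ in the numerator. Changing one factor at a time gives
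\begin{equation}\label{eq:tele}
\pi_\mu(\omega)-\pi_{2\mu}(\omega)=\sum_{i=1}^l\Big(\prod_{j<i}\frac{w^\mu_{e_j}}{d(v_j)}\Big)\big(w^\mu_{e_i}-w^{2\mu}_{e_i}\big)\Big(\prod_{j>i}\frac{w^{2\mu}_{e_j}}{d(v_{j-1})}\Big).
\end{equation}
The first product is the probability that a $\mu$-walk from $v_{i-1}$ follows $\omega$ backwards to $v_0$. The second is the probability that a $2\mu$-walk from $v_i$ follows $\omega$ to $v_l$. So, if sides were never cut off, the probes of scale $\mu$ that trace $\omega$ would have mass $\frac12(\pi_\mu(\omega)-\pi_{2\mu}(\omega))$. Summing over $J$ gives $\frac12\pi_{\mu_0}(\omega)$, where $\mu_0=\min J$. This proves the upper bound.

For the lower bound, identity~\eqref{eq:tele} with $(0,\mu_0)$ in place of $(\mu,2\mu)$ shows that
\[ \tfrac12\sum_\omega(\pi(\omega)-\pi_{\mu_0}(\omega))\le m\mu_0\le\delta/(8NW). \]
By Lemma~\ref{lem:T0}, cutting off sides loses a further mass of at most $\delta/(8NW)$. The ends of each lost excursion are connected in $G-D$, so they satisfy $(x_a-x_b)^2\le NW\,\SC_{G-D,T}(x)$.
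\end{proof}

\subsection{Domination by the Certificates}

We next show that the probes of scale $\mu$ have at most a constant times the energy of $X_\mu$, even though the weights of $X_\mu$ are capped.

We need the \emph{loop erasure} of an excursion $\omega$ with distinct ends. Write $\omega=\beta_0f_1\beta_1f_2\cdots f_p\beta_p$, where each $f_i$ is a single step and each $\beta_i$ is the closed walk, possibly empty, from the current vertex to the last visit of $\omega$ to that vertex. Then $\LE(\omega)=f_1\cdots f_p$ is a simple path with the same ends as $\omega$. If $y$ is a function on directed edges with $y(u,v)=-y(v,u)$, we write $y(\omega)$ for its sum along $\omega$. The next lemma is in the spirit of known identities for cycle-rooted spanning forests~\cite{KK17}.

\begin{lemma}\label{lem:le}
For every such $y$, summing over excursions with distinct ends,
\[ \sum_\omega\pi(\omega)\,y(\LE(\omega))^2\le2\sum_{e\in E}w_e\,y(e)^2. \]
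\end{lemma}
\begin{proof}
Replace $y(u,v)$ by $y(u,v)+g_v-g_u$, where $g$ vanishes on $T$ and is chosen to minimize the right-hand side. This does not change the left-hand side. By optimality, $\sum_{v}w_{uv}\,y(u,v)=0$ at every non-terminal $u$.

The excursions with a given first step $e$ have weights $w_e$ times the law of an ordinary random walk run until it hits $T$. Along this walk the values of $y$ are martingale differences. Summing over all excursions, we get
\[ \sum_\omega\pi(\omega)\,y(\omega)^2=\sum_\omega\pi(\omega)\sum_iy(e_i)^2 . \]
Splitting an excursion at a traversal of the directed edge $(u,v)$ shows that the total weight of such traversals is $w_{uv}\Pr_u[\text{hit }T]\Pr_v[\text{hit }T]\le w_{uv}$. Therefore $\sum_\omega\pi(\omega)y(\omega)^2\le2\sum_ew_ey(e)^2$.

Finally, let $\omega^*$ be obtained from $\omega$ by reversing every $\beta_i$. This map is an involution that preserves $\pi$ and $\LE$, and $y(\omega)+y(\omega^*)=2y(\LE(\omega))$. Hence $y(\LE(\omega))^2\le\frac12(y(\omega)^2+y(\omega^*)^2)$, and the lemma follows.
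\end{proof}

The \emph{trajectory} of a probe is the walk formed by its root edge and its two sides, where each side is stopped when it reaches $T_0$. A pair $\{a,b\}$ of distinct terminals is a \emph{link} of a live probe if some contiguous piece of the trajectory is an excursion between $a$ and $b$ that avoids $F$. For example, the ends of an active probe form a link.

\begin{lemma}[Domination]\label{lem:dom}
Fix a state and a scale $\mu$. Assign a link $\{a_z,b_z\}$ to each probe in some set $Z$ of live probes of scale $\mu$. Then $\int_Z(x_{a_z}-x_{b_z})^2\,d\nu\le8\,\EE_{X_\mu}(x)$ for all $x\in\R^V$.
\end{lemma}
\begin{proof}
For each $z\in Z$ fix a piece $\omega_z$ of the trajectory that witnesses its link. If the piece contains the root step, direct it from the first side to the second. Otherwise it lies in one side, and we direct it as that side travels. We claim that for every excursion $\omega$,
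\begin{equation}\label{eq:occ}
\nu\{z\in Z:\omega_z=\omega\}\le\tfrac32\,\pi(\omega).
\end{equation}
Pieces containing the root step contribute at most $\pi(\omega)/2$, by~\eqref{eq:tele}. Next, the first sides that start at a vertex $u$ have mass at most $c_\mu(u)/2$. The transition matrix $\mathbf P$ of the $\mu$-walk satisfies $d^T\mathbf P=d^T-c_\mu^T$, so $\sum_{t\ge0}c_\mu^T\mathbf P^t\le d^T$. The visits of first sides to the initial vertex $v_0$ of $\omega$ thus have total mass at most $d(v_0)/2$. Each visit is followed by $\omega$ with probability at most $\pi(\omega)/d(v_0)$, so first sides contribute at most $\pi(\omega)/2$. The same holds for second sides, because $c_\mu\le c_{2\mu}$. This proves~\eqref{eq:occ}.

Call an edge of $X_\mu$ \emph{heavy} if $w_e>\kappa\mu$, and \emph{light} otherwise. The path $\LE(\omega_z)$ lies in $X_\mu$. Summing the increments of $x$ along it, write $\pm(x_{a_z}-x_{b_z})=\Delta^{\rm light}_z+\Delta^{\rm heavy}_z$.

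Let $y(u,v)=x_v-x_u$ on light edges and $y=0$ on all other edges. Light edges have the same weight in $G$ and in $X_\mu$. So~\eqref{eq:occ} and Lemma~\ref{lem:le} give $\int_Z(\Delta^{\rm light}_z)^2d\nu\le3\,\EE_{X_\mu}(x)$.

The path $\LE(\omega_z)$ has at most $2\ell$ edges, and all its vertices lie in $z[T_0]$. By Lemma~\ref{lem:T0}, the probes of scale $\mu$ whose path contains a given edge have mass at most $\sigma\mu/2$. By Cauchy--Schwarz,
\[ \int_Z(\Delta^{\rm heavy}_z)^2\,d\nu\le2\ell\cdot\frac{\sigma\mu}2\sum_{uv\text{ heavy}}(x_u-x_v)^2\le\EE_{X_\mu}(x). \]
The two bounds together give the constant $2(3+1)=8$.
\end{proof}

For $U\subseteq V$, define the \emph{wired resistance} of a probe $z$ of scale $\mu$ by
\[ \rho^U_z(a,b)=\sup\{(x_a-x_b)^2:\EE_{X_\mu}(x)\le1,\ x\text{ is constant on }U\}. \]
It is at most $\rho_z(a,b)$, it does not increase when $U$ grows, and it is zero for $a,b\in U$. It does not change when edges with both endpoints in $U$ are removed from $X_\mu$.

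\begin{lemma}[Wiring]\label{lem:wire}
Fix a state, and assign a link $\{a_z,b_z\}$ to each probe in some set $Z$ of live probes of any scales. For every $U\subseteq V$,
\[ \int_Z(\rho_z-\rho_z^U)(a_z,b_z)\,d\nu\le8|J|\,|U|. \]
\end{lemma}
\begin{proof}
Fix a scale $\mu$. The energy $\EE_{X_\mu}$ defines an inner product on $\R^V$ modulo the vectors that are constant on each component of $X_\mu$. Let $Y$ be the image of the vectors that are constant on $U$. It has codimension at most $|U|$.

For $a,b$ in one component, $\rho_z(a,b)$ is the squared norm of the functional $x\mapsto x_a-x_b$, and $\rho^U_z(a,b)$ is the squared norm of its restriction to $Y$. Their difference is therefore $\sum_i(x^i_a-x^i_b)^2$, where the $x^i$ form an orthonormal basis of $Y^\perp$. By Lemma~\ref{lem:dom}, each $x^i$ contributes at most $8$ to the integral. Now sum over the scales.
\end{proof}

\subsection{The Load of a Vertex}

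Fix $F$ and the certificates. For $A\subseteq T$ and $v\notin T$, the \emph{load} of $A$ on $v$ is
\[ \lambda(v;A,T)=\int_{z\text{ live},\ v\in z[T]}\ \sum_{a\in A\cap z[T]}\rho_z(a,v)\,d\nu . \]
Terminals have load zero. We define $\lambda^U$ in the same way, with $\rho^U_z$ in place of $\rho_z$. For fixed $A$, neither quantity increases when $T$ grows. By~\eqref{eq:range} and Lemma~\ref{lem:T0}, $\lambda\le2\ell\sigma$.

We say that $A$ is \emph{$(U,\theta)$-balanced}, for $U\subseteq A$, if $\lambda^U(v;A\setminus U,A)\le\theta$ for all $v$. The next lemma says that a set of vertices cannot all remain overloaded once the other members of the set are terminals.

\begin{lemma}\label{lem:exchange}
Let $A$ be the terminal set of a state, and suppose that it is $(U,\theta)$-balanced. Let $T\supseteq A$ and $S\subseteq V\setminus T$. Then
\[ \sum_{v\in S}\max\big\{\lambda(v;A,(T\cup S)\setminus\{v\})-\theta,\ 0\big\}\le32|J|\,(|U|+|S|). \]
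\end{lemma}
\begin{proof}
Write $T^+=T\cup S$. For $a\in A$ and $v\in S$ that are connected in the certificate of $z$,
\[ \rho_z(a,v)\le\mathbf 1[a\notin U]\,\rho^U_z(a,v)+(\rho_z-\rho_z^{U\cup S})(a,v). \]
Indeed, $\rho_z^{U\cup S}(a,v)$ is zero if $a\in U$, and is at most $\rho^U_z(a,v)$ otherwise. The first term contributes at most $\theta$ to the load on each $v$, since $A$ is balanced and $T^+\setminus\{v\}\supseteq A$. The second term is nonnegative. It remains to bound its integral, summed over all pairs $(a,v)\in A\times S$ with $a,v\in z[T^+\setminus\{v\}]$.

A probe $z$ has at most four such pairs. The vertex $v$ must be the first vertex of $T^+$ on one of the sides, and $a$ must be one of the at most two terminals in $z[T^+\setminus\{v\}]$.

Each such pair is a link for the terminal set $T^+$. If $a$ is the first vertex of $T^+$ on one side, then $v$ is the first on the other, and they are the ends of $z$. Otherwise, the side that sees $a$ visits $v$, and no other vertex of $T^+$, before reaching $a$. The piece from its last such visit to $v$ up to $a$ is an excursion. It avoids $F$, because each of its steps starts outside $T$.

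Four applications of Lemma~\ref{lem:wire}, with the wired set $U\cup S$, complete the proof.
\end{proof}

\section{Dynamic Algorithms for Effective Resistances in General Graphs}

We first prove Theorem~\ref{thm:core}, and then derive Theorems~\ref{thm:asc} and~\ref{thm:main} from it.

\subsection{Dynamic Approximate Schur Complement}

For now, let $G$ be as in Section~\ref{sec:walks}, and let the batches contain only deletions and terminal requests. We maintain a state in which $D$ is the set of deleted edges and $T$ contains every requested vertex, together with a $\delta$-ASC $H$ of $G-D$ onto $T$. Probes are always walks in the initial graph $G$. Insertions and large degrees are treated at the end of this subsection.

\paragraph*{Data Structure.}
Besides the state, we keep three things.
\begin{enumerate}
\item \emph{Sketches}, from which we compute estimates $\tilde\rho_z$ of the resistances $\rho_z$.
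\item $O(\Lambda^3)$ independent \emph{control families}, used to estimate loads. Each has $q'=\lceil C\ell^2\sigma\log N\rceil$ independent probes per root.
\item A \emph{main family} of $q=2\ell\Gamma$ independent probes per root, from which $H$ is sampled. It never influences the state.
\end{enumerate}
All probes are drawn once, during initialization. For every vertex $v$ we list the stored probes with $v\in z[T_0]$. By Lemma~\ref{lem:T0} and the Chernoff bound, w.h.p.\ every list has length at most $\Pi$.

\paragraph*{Maintaining the Certificates.}
Let $\phi_i=1/(6^ik)$. We say that an edge is \emph{cut} when it is deleted from $G$ or removed from some certificate. Every cut edge is put into $F$.

\begin{lemma}\label{lem:cert}
One can maintain the certificates so that w.h.p.\ all their components, ignoring weights, are $\phi_i$-expanders after batch $i$. Initialization takes time $m\Pi$ and cuts $\Lambda^{O(1)}m/k$ edges. A batch of size $b$ takes time $b\Pi$ and cuts $\Lambda^{O(1)}b$ edges. Certificates never gain edges.
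\end{lemma}
\begin{proof}
Initially, apply Theorem~\ref{thm:sw}(1) with $\phi_0$ to the edges with $w_e>\mu$, separately for each scale $\mu$.

In batch $i+1$, consider a component of $X_\mu$ with $m'$ edges, of which $b'\ge1$ are deleted. If $b'\le\phi_im'/10$, obtain $P$ from Theorem~\ref{thm:sw}(2). Otherwise let $P$ be the whole component. In both cases $P$ has volume at most $20b'/\phi_i$. Cut the at most $4b'$ edges leaving $P$, and decompose the graph induced on $P$ with parameter $\phi_i$. This cuts $b'\log^{O(1)}N$ more edges, and all resulting components are $\phi_{i+1}$-expanders. Only the vertices of $P$ need new component labels.
\end{proof}

The certificates depend only on the deletions and on the randomness used in this lemma. The following lemma is proved in Appendix~\ref{app:4}.

\begin{lemma}\label{lem:sketch}
Let $\zeta=1/(10\xi\ell\sigma)$. One can maintain a sketch for each vertex and scale with the following properties, w.h.p. If $a\ne b$ lie in one component of $X_\mu$, their two sketches determine, in time $\Pi$, an estimate within a factor $1\pm\zeta$ of $R_{X_\mu}(a,b)$. Initialization takes time $m\Pi$. A batch of size $b$ takes time $b\Pi$ and changes at most $b\Pi$ sketches.
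\end{lemma}

\paragraph*{Balancing the Loads.}
A control family gives an estimate $\tilde\lambda(v;A,T)$ of the load. It is the sum of
\[ \frac{\alpha_r}{q'}\sum_{a\in A\cap z[T]}\tilde\rho_z(a,v) \]
over the live probes $z$ of the family with $v\in z[T]$, where $r$ is the root of $z$.

Algorithm~\ref{alg:balance} uses these estimates to add terminals. Its parameters are $Q=\lceil C\log N\rceil$ and $\eta=32|J|(2Q+1)$. The global variable $\theta$ is initially zero.

\begin{algorithm2e}[htb]
\caption{\textsc{Balance}$(U)$}\label{alg:balance}
\While{$U\neq\emptyset$}{
 Set $A\gets T$ and $g\gets\lfloor|U|/(2Q)\rfloor$.\\
 \For{$p=1,\dots,Q$}{
  Take a control family that has not been used before.\\
  Let $B_p=\{v\notin T:\tilde\lambda(v;A,T)>\theta+2\eta+2p\}$.\\
  Add a uniformly random subset of $B_p$ of size $\min\{g,|B_p|\}$ to $T$.
 }
 Set $U\gets T\setminus A$ and $\theta\gets\theta+2\eta+2Q+1$.
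}
\end{algorithm2e}

\begin{lemma}\label{lem:balance}
Suppose that $T$ is $(U,\theta)$-balanced. Then \textsc{Balance}$(U)$ adds at most $|U|$ terminals, uses $O(\Lambda^2)$ control families and increases $\theta$ by $O(\Lambda^3)$. Afterwards, w.h.p.\ $\lambda(v;T,T)\le\theta$ for all $v$.
\end{lemma}
\begin{proof}
An iteration of the outer loop adds at most $gQ\le|U|/2$ terminals, and these form the next set $U$. So there are $O(\log N)$ iterations, and the first three claims follow.

We next check that w.h.p.\ every estimate used has additive error at most $1$. The family used in a round has not influenced any earlier decision. Condition on the state and on the sketches. Then $\tilde\lambda(v;A,T)$ is a sum of independent terms in $[0,4\ell/q']$. Its mean is within $2\ell\sigma\zeta\le1/5$ of the true load, which is at most $2\ell\sigma$. Bernstein's inequality and the choice of $q'$ give the claim.

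Now consider one iteration, and assume that $A$ is $(U,\theta)$-balanced and that the estimates are accurate. A vertex of $B_{p+1}$ has load more than $\theta+2\eta+2p+1$ after round $p$. Its load before round $p$ was at least as large, so it belongs to $B_p$. In particular, if $|B_p|\le g$, then $B_{p+1}=\emptyset$.

Suppose that $|B_p|>g$. Let $S'$ be the set added in round $p$, and let $v$ be a uniform element of $B_p\setminus S'$. Then $S=S'\cup\{v\}$ is a uniform $(g+1)$-subset of $B_p$, and $v$ is uniform in $S$. By Lemma~\ref{lem:exchange}, the expected excess of the new load on $v$ over $\theta$ is at most
\[ 32|J|\,\frac{|U|+g+1}{g+1}\le\eta , \]
since $g+1>|U|/(2Q)$. This includes the case $g=0$. Every vertex of $B_{p+1}$ has excess more than $2\eta$. By Markov's inequality, the expected size of $B_{p+1}$ is at most $|B_p|/2$.

Thus w.h.p.\ $B_Q=\emptyset$, and so $\lambda(v;A,T)\le\theta+2\eta+2Q+1$ for all $v$. Since $\lambda^U\le\lambda$, the set $T$ is $(U,\theta)$-balanced for the new values of $U$ and $\theta$. On termination $U=\emptyset$, and this is the last claim.
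\end{proof}

\paragraph*{Initialization.}
Compute $T_0$, the certificates, the sketches and all families of probes. Let $T$ consist of $T_0$ and the endpoints of $F$. This set is trivially $(T,0)$-balanced, and we call \textsc{Balance}$(T)$. Afterwards $|T|\le\Lambda^{O(1)}(m/k+1)$.

The graph $H$ consists of the edges in $F\setminus D$ and at most one edge for each active probe of the main family. To \emph{sample} such a probe $z$, with root $r$ and ends $a,b$, set
\[ \hat\rho_z=\tilde\rho_z(a,b),\qquad p_z=\Gamma\alpha_r\hat\rho_z/q . \]
With probability $p_z$, add an edge $ab$ of weight $1/(\Gamma\hat\rho_z)$ to $H$. By~\eqref{eq:range}, $p_z\le1$. Initially we sample every active probe of the main family.

\paragraph*{Handling Deletions and Terminal Additions.}
A batch of size $b$ is processed in four steps.
\begin{enumerate}
\item Update $D$, $F$, the certificates and the sketches, and update the edges of $F\setminus D$ in $H$.
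\item Let $U$ consist of the requested vertices and the endpoints of all edges cut in this batch. Add $U$ to $T$. By Lemma~\ref{lem:cert}, $|U|\le\Lambda^{O(1)}b$.
\item Call \textsc{Balance}$(U)$.
\item Remove from $H$ the edges of probes that are no longer active. Sample an active probe of the main family afresh, discarding its old edge, if it has just become active, if its ends have changed, or if its estimate $\tilde\rho_z(a,b)$ has grown by a factor of more than $1+1/\xi$ during this batch.
\end{enumerate}

The edges removed from the certificates have both endpoints in $U$. So the new wired resistances $\rho_z^U$ are at most the old resistances $\rho_z$. The set of live probes and the sets $z[T]$ only shrink, and every terminal outside $U$ is an old one. Hence, if all loads were at most $\theta$ before the batch, then $T$ is $(U,\theta)$-balanced after step 2. By induction and Lemma~\ref{lem:balance}, and since $\xi\le\Lambda$, w.h.p.\ after initialization and after every batch
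\begin{equation}\label{eq:inv}
\lambda(v;T,T)\le\theta=O(\Lambda^4)\qquad\text{for all }v.
\end{equation}

In the next two lemmas we condition on all randomness other than the main family and its sampling coins. This fixes the sequence of states and estimates, and the probes of the main family remain independent.

\begin{lemma}\label{lem:approx}
After every batch, w.h.p.\ $\EE_H\approx_\delta\SC_{G-D,T}$.
\end{lemma}
\begin{proof}
Let $z$ be active with ends $a,b$. Since it was last sampled, its estimate has grown by a factor of at most $(1+1/\xi)^\xi\le e$, and $\rho_z(a,b)$ has not decreased. Hence
\begin{equation}\label{eq:hat}
\rho_z(a,b)/4\le\hat\rho_z\le2\rho_z(a,b).
\end{equation}
By~\eqref{eq:range}, the edge of $z$ has weight at most $4/(\Gamma R_{G-D}(a,b))$. Given $z$, its expected weight is $p_z/(\Gamma\hat\rho_z)=\alpha_r/q$. So $\Ex\,\EE_H$ is the middle expression in Lemma~\ref{lem:mean}. Applying Lemma~\ref{lem:bern} to the sampled edges gives $(1-\delta/2)\SC_{G-D,T}\le\EE_H\le(1+\delta/4)\SC_{G-D,T}$.
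\end{proof}

By~\eqref{eq:range} and~\eqref{eq:hat}, the weights of $H$ also lie in the range claimed in Theorem~\ref{thm:core}.

\begin{lemma}\label{lem:recourse}
For some $\gamma=(\Lambda/\delta)^{O(1)}$, w.h.p.\ $H$ starts with at most $\gamma(m/k+1)$ edges, and a batch of size $b$ changes at most $\gamma b$ of its edges.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:cert} accounts for the edges of $F\setminus D$. Define the \emph{cost} of a probe to be $\rho_z(a,b)$ if it is active with ends $a,b$, and zero otherwise. By~\eqref{eq:hat}, the expected number of edges of $H$ that come from a given set of probes is at most $2\Gamma$ times the integral of the cost over that set. By the Chernoff bound, it suffices to bound such integrals.

Initially, Lemma~\ref{lem:wire} with $U=T$ bounds the total cost by $8|J||T|$. This proves the first claim.

Now consider a batch. Unprimed symbols refer to the state before it, and primed symbols to the state after it. Let $U^*=U\cup(T'\setminus T)$, where $U$ is the set from step 2. By Lemma~\ref{lem:balance}, $|U^*|\le2|U|\le\Lambda^{O(1)}b$. As above, $\rho_z'^{\,U^*}\le\rho_z$. Lemma~\ref{lem:wire}, applied in the new state to the ends of the active probes, gives
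\begin{equation}\label{eq:inc}
\int_{\text{active after the batch}}(\rho'_z-\rho_z'^{\,U^*})(a,b)\,d\nu\le8|J||U^*|.
\end{equation}
We bound the old and new costs of the probes affected by step 4.

(1) \emph{Probes that stay active with the same ends.} Their estimate has grown by a factor of more than $1+1/\xi$. Since $\zeta\le1/(10\xi)$, this implies $\rho'_z\ge(1+0.6/\xi)\rho_z$. So both costs are at most $\rho'_z\le3\xi(\rho_z'-\rho_z)\le3\xi(\rho_z'-\rho_z'^{\,U^*})$, and~\eqref{eq:inc} bounds their integral by $O(\xi|J||U^*|)$.

(2) \emph{The old cost of the other affected probes.} Suppose first that $z[T]$ contains some $v\in T'\setminus T$. The old cost is then at most $\rho_z(a,v)+\rho_z(b,v)$. Over all such probes, it integrates to at most $\sum_{v\in T'\setminus T}\lambda(v;T,T)\le\theta|U^*|$, by~\eqref{eq:inv}.

Otherwise the ends of $z$ did not change, so its root edge has just joined $F$. The endpoints of this edge lie in $T'\cap z[T]$, hence in $T$, so they are the ends of $z$. Thus the old cost is at most $1/\mu$, where $\mu$ is the scale of $z$. At most $3|U|/2$ edges join $F$, and each carries mass at most $\mu$ at scale $\mu$. These probes contribute $O(|J||U^*|)$.

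(3) \emph{The new cost of the other affected probes.} By~\eqref{eq:inc}, it suffices to integrate $\rho_z'^{\,U^*}$ at the new ends. This vanishes if both ends lie in $U^*$. The ends cannot both lie in $T$, since $z$ would then have been active before with the same ends. In the remaining case one end $v$ lies in $T'\setminus T$ and the other end $a$ lies in $T$. Both belong to $z[T]$, and $\rho_z'^{\,U^*}(a,v)\le\rho_z(a,v)$. The integral is again at most $\sum_{v\in T'\setminus T}\lambda(v;T,T)\le\theta|U^*|$.

Altogether, w.h.p.\ $O(\Gamma\Lambda^4|U^*|)$ sampled edges change.
\end{proof}

\paragraph*{Running Time.}
For every control family we maintain all values $\tilde\lambda(v;A,T)$ for the current sets $A$ and $T$. We keep the non-terminals sorted by these values in a search tree with subtree sizes. This lets us count $B_p$ and sample from it in time $O(\Lambda)$ per element.

A probe has to be re-examined, in any family, only when a vertex of $z[T_0]$ joins $T$ or $A$, when the sketch of such a vertex changes, or when its root edge joins $F$. A batch of size $b$ causes at most $b\Pi$ such events. Each concerns at most $\Pi$ probes, and each probe is processed in time $\Pi$. So a batch takes time $b\Pi$. By the same count, initialization takes time $m\Pi$.

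\paragraph*{Handling Edge Insertions and Large Degrees.}
Let $G$ now be an arbitrary loopless multigraph with $m$ edges. Form $\hat G$ by replacing each vertex $v$ with a path that has one vertex for each edge at $v$. Attach each edge to its own two path vertices, and identify the first vertex of the path with $v$. Give the path edges weight $2Wm^2/\delta$. Then $\hat G$ is simple, has maximum degree three and has at most $3m$ edges. The following lemma is proved in Appendix~\ref{app:4}.

\begin{lemma}\label{lem:degree}
For every set $D$ of edges of $G$, we have $\SC_{\hat G-D,V}\approx_\delta\EE_{G-D}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Run the data structure above on $\hat G$. To insert an edge, request its endpoints as terminals and copy the edge into $H$. If that edge is deleted later, remove the copy. A requested vertex that does not occur in $\hat G$ is simply added to $H$.

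Each operation causes at most two requests and one direct change to $H$. By Fact~\ref{fact} and Lemmas~\ref{lem:approx} and~\ref{lem:degree}, $\SC_{H,K}\approx_{2\delta}\SC_{G,K}$. Halving $\delta$ gives the first claim. The other two follow from Lemma~\ref{lem:recourse} and the running time analysis.
\end{proof}

\subsection{Extension to Dynamic All-Pairs Effective Resistance}

We return to the setting of Theorem~\ref{thm:main}. Put
\[ h=\Big\lceil\sqrt{\log_2 n\cdot\log_2(\log_2(nW)/\eps)}\,\Big\rceil,\qquad L=\Big\lceil\frac{2\log_2n}h\Big\rceil,\qquad\delta=\frac\eps{2L+4},\qquad\xi=\big\lceil\sqrt{\log_2n}\,\big\rceil+2 . \]
We may assume that $h\le c_1\log n$ for a small constant $c_1$. Otherwise $\tau\ge n^3$, and Gaussian elimination at query time is fast enough.

We use Theorem~\ref{thm:core} with $N=n^4$ and with weight bounds of at most $Wn^{O(L)}$. So we can fix one value of $\gamma$, with $\log\gamma=O(\log(\log(nW)/\eps))$, for all uses. Let $k=2^h(\xi+2)\lceil\gamma\rceil$. Then $k$, $\Pi$ and $(2\gamma)^L$ are all $2^{O(h)}$. If $c_1$ is small enough, the hypotheses of Theorem~\ref{thm:core} hold for all graphs below.

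\begin{lemma}\label{lem:batch}
There is a data structure that is initialized in time $(m+n)2^{O(h)}$ and then processes up to $\xi-1$ batches of edge updates, followed by one query $K$. For every fixed input, w.h.p.\ a batch of size $b$ takes time $b\,2^{O(h)}$, and the query returns an $(\eps/2)$-ASC onto $K$ in time $|K|2^{O(h)}$.
\end{lemma}
\begin{proof}
Let $G_0=G$. For $j<L$, level $j$ runs Theorem~\ref{thm:core} on $G_j$, and its output is $G_{j+1}$. The weight bound grows by a factor $n^{O(1)}$ per level. At initialization every $G_j$ has at most $m+2\gamma$ edges, which gives the claimed initialization time.

Let $M_j=2^{h(L-j)}k$. We keep the invariant that $G_j$ has at most $M_j$ edges until the query arrives. It holds for $j=0$, because $M_0\ge n^2$.

Suppose that level $j$ receives a batch of $b_j$ edge updates. If $b_j\le M_j/k$, it processes the batch and passes at most $\gamma b_j$ updates to the next level. Otherwise we apply the batch to $G_j$ and rebuild levels $j,\dots,L-1$ with fresh randomness. This takes time $LM_j\Pi\le b_jLk\Pi$. In either case $G_{j+1}$ has at most
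\[ \gamma(M_j/k+1)+\xi\gamma M_j/k\le M_{j+1} \]
edges. Since $b_j\le\gamma^jb$, the whole batch takes time $b\,2^{O(h)}$.

For the query, we go through the levels once more, this time without rebuilding. Level $j$ receives one batch, consisting of requests for all of $K$ and the changes made by level $j-1$. Its size is at most $(2\gamma)^j|K|$. At the end, $G_L$ has at most $k+(2\gamma)^L|K|$ edges, and $\SC_{G_L,K}\approx_{L\delta}\SC_{G,K}$. We return the result of Lemma~\ref{lem:static} on $G_L$, and the total error is $(L+1)\delta\le\eps/2$.

The input to a level, including the times at which it is rebuilt, depends only on the updates and on the randomness of earlier levels. So Theorem~\ref{thm:core} applies to every level.
\end{proof}

It remains to turn batches into worst-case bounds. This reduction is due to~\cite{NSW17,JS21}, and we include a short version of it.

\begin{proof}[Proof of Theorem~\ref{thm:asc}]
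Store all memory in a persistent search tree~\cite{DSST89}. At the cost of a logarithmic factor, we can then modify any \emph{version} of the data structure, or of the graph, while the old version remains available.

Let $\xi'=\xi-2$, $\beta=4^{\xi'}$ and $t_i=\beta^{\xi'-i}$ for $0\le i\le\xi'$. Then $t_0\ge n^2$ and $t_{\xi'}=1$. The structure built during preprocessing is the first finished version of every \emph{rank} $0,\dots,\xi'$.

Whenever the number $t$ of updates so far is a multiple of $t_i$, we start building a version of rank $i$ for the graph at time $t$. For $i=0$ we initialize Lemma~\ref{lem:batch} from scratch. For $i\ge1$ we take the latest finished version of rank $i-1$ and apply the net effect of the updates it lacks as one batch. The work is spread evenly over the next $t_i$ updates.

The latest finished version of rank $i$ therefore lacks at most $2t_i$ updates. So a batch for rank $i$ has size at most $2\beta t_i$, and each rank costs $\beta\,2^{O(h)}=2^{O(h)}$ time per update. For rank $0$ this holds because the graph has at most $n^2\le t_0$ edges.

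To answer a query, take the latest finished version of rank $\xi'$. Apply the at most two missing updates as a batch, run the query, and discard the changes.

Each answer comes from one initialization followed by at most $\xi-1$ batches, and these are determined by the update sequence alone. Every computation draws fresh random bits, so Lemma~\ref{lem:batch} shows that the answer is correct w.h.p. We abandon any computation that exceeds its time bound and count this as a failure. The time bounds then hold with certainty.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Query $K=\{s,t\}$ in Theorem~\ref{thm:asc}, and return the reciprocal of the total weight between $s$ and $t$ in the answer. By Fact~\ref{fact}, this is within a factor $e^{\pm\eps/2}$ of $R_G(s,t)$, and hence within a factor $1\pm\eps$. For a fixed pair, run this query after every update and store the result.
\end{proof}

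\paragraph{Remark.}
Queries do not change the data structure. By a union bound over all pairs, the pairs queried in Theorem~\ref{thm:main} may therefore depend on earlier answers. Only the edge updates need to be oblivious.

\appendix

\section{Missing Proofs from Section~\ref{sec:walks}}\label{app:3}

\begin{proof}[Proof of Lemma~\ref{lem:T0}]
Put each vertex into $T_0$ independently with probability $1/k$. W.h.p.\ this selects $O(m/k+\Lambda)$ vertices. The total mass of all probes is at most $\sum_ew_e\le NW$. So the expected mass in part 1 is at most $2NW(1-1/k)^\ell\le2NWe^{-C\Lambda}$, and Markov's inequality proves part 1.

Next draw one probe for each of the at most $2m|J|$ roots. Add to $T_0$ every vertex that is recorded by at least $4\ell k|J|$ of these probes. A probe records at most $2\ell$ vertices, so at most $m/k$ vertices are added. By the Chernoff bound, w.h.p.\ every vertex $v\notin T_0$ satisfies $\sum_r\Pr[z_r\text{ records }v]\le8\ell k|J|$.

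A side that sees a vertex $v\in T_0$ either starts at $v$ or records a neighbor of $v$ that lies outside $T_0$. There are at most $6|J|$ roots with endpoint $v$, and $v$ has at most three neighbors. The sum in part 2 is therefore at most $6|J|+24\ell k|J|\le\sigma$.
\end{proof}

\section{Missing Proofs from Section 4}\label{app:4}

\begin{proof}[Proof of Lemma~\ref{lem:sketch}]
Fix a scale $\mu$. Let $\mathbf L$ be the Laplacian of $X_\mu$, and let $\mathbf P=\mathbf I-\mathbf L/(6\kappa\mu)$. Weighted degrees in $X_\mu$ are at most $3\kappa\mu$. So $\mathbf P$ is symmetric and stochastic, with eigenvalues in $[0,1]$.

All weights in $X_\mu$ are at least $\mu$, and every component is a $\phi_\xi$-expander. By Cheeger's inequality, $\mathbf P$ has spectral gap at least $\psi=\phi_\xi^2/(12\kappa)$ on each component. For distinct $a,b$ in one component,
\[ 6\kappa\mu\,R_{X_\mu}(a,b)=\sum_{t\ge0}\big(\mathbf P^t_{aa}+\mathbf P^t_{bb}-\mathbf P^t_{ab}-\mathbf P^t_{ba}\big)\ge2 . \]
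The terms with $t\ge t^*:=\lceil\psi^{-1}\ln(2/(\psi\zeta))\rceil$ sum to at most $2(1-\psi)^{t^*}/\psi\le\zeta$.

The sketch of $a$ consists of $q''=\lceil C(t^*/\zeta)^2\log N\rceil$ independent $\mathbf P$-walks from $a$, each run for the times $0,\dots,t^*-1$. By Hoeffding's inequality, w.h.p.\ their average number of visits to any vertex $b$ is within $\zeta/4$ of $\sum_{t<t^*}\mathbf P^t_{ab}$. Combining the four averages gives additive error at most $2\zeta$, and hence relative error at most $\zeta$.

To maintain the walks, draw a uniform number in $[0,1]$ for each step once and for all. At each vertex, assign disjoint intervals to the incident edges of the initial certificate, with lengths equal to their transition probabilities. A step crosses the edge whose interval contains its number, provided that this edge is still in $X_\mu$. Otherwise it stays in place. The certificates are independent of these numbers, so after every batch the walks have the correct law.

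A walk changes only if it visits an endpoint of an edge removed from $X_\mu$. Since $\mathbf P$ is doubly stochastic, the expected number of walks that visit a given vertex is at most $q''t^*$, and w.h.p.\ the number is at most $2q''t^*\le\Pi$. We keep these walks in a list at the vertex and recompute them when an incident edge is removed. A batch of size $b$ removes $\Lambda^{O(1)}b$ edges, which gives the stated bounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:degree}]
Extending $x\in\R^V$ by a constant on each path shows that $\SC_{\hat G-D,V}(x)\le\EE_{G-D}(x)$.

Conversely, let $y$ be any extension of $x$. Let $\EE_u$ be its energy on the path of $u$, and let $u_e$ be the vertex of this path that carries the edge $e$. The path has fewer than $m$ edges, each of weight $2Wm^2/\delta$. So $(y_u-y_{u_e})^2\le\delta\EE_u/(2Wm)$. For an edge $e=uv$,
\[ (x_u-x_v)^2\le(1+\delta)(y_{u_e}-y_{v_e})^2+2(1+1/\delta)\big[(y_u-y_{u_e})^2+(y_v-y_{v_e})^2\big]. \]
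Multiply by $w_e\le W$ and sum over $e\notin D$. Each vertex lies on at most $m$ edges, so $\EE_u$ receives a coefficient of at most $1+\delta$. Hence $\EE_{G-D}(x)\le(1+\delta)\,\EE_{\hat G-D}(y)$, as required.
\end{proof}

\end{document}
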